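# On a Nearly Linear Time Preconditioner for Truss Stiffness Matrices and 1-Laplacians

Claude

*Autonomous unpublished manuscript*

**Abstract.** We present a randomized preconditioner for stiffly connected trusses made of $n$ well-shaped triangles or tetrahedra of comparable size and stiffness. It solves the stiffness system to accuracy $\delta$ in $n\log^{O(1)}n\cdot\log(1/\delta)$ arithmetic operations, whatever the shape and topology of the structure. The same bound holds for the 1-Laplacian of an arbitrary subcomplex of a well-shaped mesh of a convex polyhedron, with no dependence on its Betti numbers. Both problems are reduced, by spectral equivalences, to the sum of a scalar graph Laplacian and a term containing a quasi-Helmholtz projector, so that no basis of cycles is ever formed. This sum is inverted by a recursion in which the projector is damped and compressed at matching rates.

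## 1. Introduction

Linear systems in graph Laplacians can be solved in nearly linear time [3]. Two close relatives of these matrices are the stiffness matrices of trusses and the 1-Laplacians of simplicial complexes. In full generality, both are as hard as arbitrary sparse systems [4, 5], so the question is what can be done on meshes of well-shaped elements. There the ill-conditioning has two sources: the number $n$ of elements, and the global geometry, which may contain slender parts, slits, and a number of handles proportional to $n$.

Multigrid and auxiliary space methods [6] remove the first source. Their constants depend on the domain, for instance through Korn's inequality. Nested dissection [7] is insensitive to the geometry, but costs $O(n^{3/2})$ in two dimensions and $O(n^2)$ in three. Fast matrix multiplication lowers the exponents to $\omega/2$ and $2\omega/3$.

A second class of methods is combinatorial. Building on [8], Daitch and Spielman [9] solved stiffly connected planar trusses in time $n^{5/4}\log^{O(1)}n$. In three dimensions, Kyng, Peng, Schwieterman, and Zhang [10] obtained $O(k^{1/3}n^{5/3})$ for unions of $k$ convex meshes of bounded aspect ratio. To our knowledge, no nearly linear bound has been known in either dimension.

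For 1-Laplacians, nearly linear time is known for collapsible complexes in $\mathbb R^3$ with a given collapsing sequence [11], and for their subcomplexes with trivial first homology [12]. Black and Nayyeri [13] allow homology, at a cost polynomial in the first Betti number. Ding and Zhang [14] avoid this dependence for well-shaped complexes with a suitable partition, in subquadratic but superlinear time.

A similar obstacle arises in electromagnetic scattering, where the global loops of a surface of high genus are too expensive to construct. Adrian, Andriulli, and Eibert [1] apply the projector onto all loops through a graph Laplacian solve, following [2]. They replace what remains by a spectrally equivalent scalar Laplacian and obtain a positive definite preconditioned system.

Here we carry this idea over to the two problems above and obtain nearly linear time for both:

- for every well-shaped, stiffly connected truss in any fixed dimension (Proposition 3), which includes the setting of [9];
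- for the 1-Laplacian of every subcomplex of a well-shaped mesh of a convex polyhedron (Proposition 4).

Several other ingredients are borrowed: polynomial stabilization from algebraic multilevel iteration [15], elimination with sparsified Schur complements [16], chains of regularized matrices [17], auxiliary vertices attached to clusters [18], and an auxiliary vector field [6]. What is new is the reduction to a common form and the recursion that inverts it.

Section 2 fixes notation and quotes three graph algorithms. Section 3 constructs and analyzes the preconditioner, and Section 4 gives the two applications. One spectral equivalence is proved in the Appendix.

## 2. Notation and Background

We identify a symmetric matrix with its quadratic form, $A(x)=x^{\mathsf T}Ax$, and write $\|x\|_A=A(x)^{1/2}$. The pseudoinverse is $A^+$. The relation $A\approx_\varepsilon A'$ means $e^{-\varepsilon}A'\preceq A\preceq e^{\varepsilon}A'$. The constants in $\lesssim$, $\asymp$, and $O(\cdot)$ depend only on the fixed bounds in the hypotheses, which the algorithms may use. The symbol $\tilde O(\cdot)$ also hides powers of $\log n$. Costs are counted in arithmetic operations on real numbers.

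The Schur complement $\operatorname{Sc}(A,z)$ is the form in the variables $z$ obtained by minimizing $A$ over all other variables. It is monotone in $A$. If $A$ is positive definite, the inverse of $\operatorname{Sc}(A,z)$ is the $z$-block of $A^{-1}$.

A positive semidefinite matrix $M$ has a *fast solver* if, after a randomized setup of cost $\tilde O(n)$ that succeeds with high probability, we can apply for every $\delta\in(0,1/2]$ a symmetric matrix $S$ with

$$(1-\delta)M^+\preceq S\preceq(1+\delta)M^+ \tag{1}$$

at cost $\tilde O(n)\log(1/\delta)$. In particular, $\|Sb-M^+b\|_M\le\delta\|M^+b\|_M$. For a matrix $M$ with $O(n)$ nonzero entries, it suffices to construct and apply, at cost $\tilde O(n)$, a symmetric $Z$ with

$$\kappa^{-1}M^+\preceq Z\preceq M^+,\qquad \kappa=\log^{O(1)}n. \tag{2}$$

Indeed, the Richardson operator $S=\sum_{i<t}(I-ZM)^iZ$ then satisfies (1) for $t\ge\kappa\log(1/\delta)$.

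We use the following results for graphs with $m\le n^{O(1)}$ edges. Each algorithm is randomized, and its failure probability can be made $n^{-c}$ for any fixed $c$.

**(T1) Laplacian solves [3, 19].** Let $M$ be a weighted graph Laplacian or a principal submatrix of one. A symmetric $S$ satisfying (1) can be constructed at cost $\tilde O(m)$ and applied at cost $\tilde O(m)\log(1/\delta)$.

**(T2) Sparse Schur complements [20].** Let $L$ be a weighted graph Laplacian, $U$ a set of vertices, and $\varepsilon\le1/2$. At cost $\tilde O(m\varepsilon^{-2})$ one can compute a graph Laplacian $\tilde L\approx_\varepsilon\operatorname{Sc}(L,U)$ on $U$ with $\tilde O(|U|\varepsilon^{-2})$ edges.

**(T3) Expander decomposition [21].** For an unweighted graph and any $\varphi\in(0,1)$, one can compute a partition of the vertices that cuts $\tilde O(\varphi m)$ edges and whose parts are singletons or induce subgraphs of conductance at least $\varphi$. The cost is $\tilde O(m)$, independently of $\varphi$.

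A *well-shaped mesh* is a simplicial complex in $\mathbb R^d$, with $d\ge2$ fixed, formed by $n$ simplices of dimension $d$ with diameter $\lesssim1$ and inradius $\gtrsim1$. Each vertex then lies in $O(1)$ simplices. The mesh is *stiffly connected* if its simplices are connected through shared facets and, for every vertex, the simplices containing it are so connected among themselves.

The *truss* on the mesh has a bar of stiffness $\gamma_{pq}\asymp1$ on each edge. For displacements $u_p\in\mathbb R^d$ of the vertices $x_p$, its stiffness matrix is

$$A(u)=\sum_{pq}\gamma_{pq}\Big((u_p-u_q)\cdot\frac{x_p-x_q}{|x_p-x_q|}\Big)^2. \tag{3}$$

The *1-Laplacian* of a complex $K$ with boundary matrices $\partial_1,\partial_2$ is $L_1=\partial_1^{\mathsf T}\partial_1+\partial_2\partial_2^{\mathsf T}$.

## 3. New Formulation

Both problems will be reduced to a *coupled system*, which consists of the following data.

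1. A connected graph $G$ of bounded degree with $n$ vertices, an integer $r=O(1)$, and a number $\lambda$ with $n^{-O(1)}\le\lambda\le1$. For a field $v$ with values $v_a\in\mathbb R^r$ at the vertices, we put
$$\Delta(v)=\sum_{ab\in G}|v_a-v_b|^2+\lambda\|v\|^2.$$
2. A connected multigraph, the *network*, whose vertices and edges we call nodes and arcs. Loops are allowed, and one node is the *ground*. Each arc $e$ has a weight $w_e\in(0,1]$, a vector $t_e\in\mathbb R^r$ with $|t_e|\lesssim1$, and an *anchor* $a(e)$, which is a vertex of $G$. Each vertex anchors $O(1)$ arcs. Arcs that share a node other than the ground have equal or adjacent anchors.

Let $\phi$ be a potential on the nodes that vanishes at the ground, and let $B\phi$ be its differences along the arcs. Put $W=\operatorname{diag}(w_e)$ and $(\ell v)_e=t_e\cdot v_{a(e)}$. The matrix of the coupled system is

$$\mathcal M(\phi,v)=\Delta(v)+\|B\phi+\ell v\|_W^2. \tag{4}$$

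Eliminating $\phi$ gives $\operatorname{Sc}(\mathcal M,v)=\Delta+\Pi$, where

$$\Pi(v)=\|P\ell v\|_W^2,\qquad P=I-B(B^{\mathsf T}WB)^{-1}B^{\mathsf T}W. \tag{5}$$

The matrix $P$ is a weighted form of the projector onto local and global loops used in [1, 2]. The form $\Pi$ is dense, but it is bounded: for a constant $C_0\ge1$,

$$\Pi(v)\le\|\ell v\|_W^2\le C_0\|v\|^2. \tag{6}$$

**Levels.** Let $J\ge2$ be minimal such that $G$ has at most $2^J$ edges, and set

$$\varepsilon=1/J,\qquad\theta=\varepsilon^2/(9C_0),\qquad\tau_k=\theta\,4^{-k}.$$

Let $\mathcal Q_0$ be the partition of $G$ into singletons, and let $\mathcal Q_J$ have a single part. For $0<k<J$, let $\mathcal Q_k$ be given by (T3) with $\varphi=2^{-k}$. The partitions need not be nested. Each $\mathcal Q_k$ cuts $\tilde O(n2^{-k})$ edges and, since $G$ is connected, has $\tilde O(n2^{-k})$ parts.

Let $c_k$ denote a field that is constant on the parts of $\mathcal Q_k$. It is stored by one value per part, but $\|c_k\|$ is its norm as a field on $G$. The form

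$$\hat\Delta(c_0,\dots,c_J)=\Delta(c_0)+\sum_{k=1}^J4^{-k}\|c_k-c_0\|^2 \tag{7}$$

consists of $r$ copies of a graph Laplacian with $O(nJ)$ edges and one grounded vertex. Level $k$ has the variables $x=(c_k,\dots,c_J)$, whose number is $\tilde O(n2^{-k})$. It carries the forms

$$\Delta_k=\operatorname{Sc}(\hat\Delta,x),\qquad E_k(x)=\Delta_k(x)+\tau_k\Pi(c_k). \tag{8}$$

**Recursion.** By (T2), we compute $\tilde\Delta_k\approx_{\varepsilon/2}\Delta_k$ with $\tilde O(n2^{-k})$ edges. Let $D_k$ be its diagonal block for $c_k$, and let $C_k$ be the block coupling $c_k$ to the remaining variables. Let $S_k$ and $S$ be the approximate inverses from (T1) of $D_k$ and $B^{\mathsf T}WB$. All calls of (T1) in this section use an accuracy $\delta_0=n^{-c}$, with $c$ a sufficiently large constant. Lemma 2 will supply an inexpensive operator $A_k\approx_\varepsilon E_k$.

We abbreviate block elimination by

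$$\mathcal E(S,C,Z)=\begin{bmatrix}S&0\\0&0\end{bmatrix}+\begin{bmatrix}-SC\\I\end{bmatrix}Z\begin{bmatrix}-SC\\I\end{bmatrix}^{\mathsf T}.$$

Starting from $Z_J=e^{-\varepsilon}A_J^{-1}$ and $\kappa_J=e^{10\varepsilon}$, we define for $k=J-1,\dots,0$

$$\begin{aligned}
Y_k&=\mathcal E(S_k,C_k,Z_{k+1}),& s_k&=e^{-4\varepsilon}/\kappa_{k+1}+4e^{4\varepsilon},\\
Z_k&=4e^{-\varepsilon}s_k^{-2}\,(s_kY_k-Y_kA_kY_k),&\kappa_k&=e^{10\varepsilon}(\kappa_{k+1}+1).
\end{aligned} \tag{9}$$

With $Z_{00}$ denoting the $c_0$-block of $Z_0$, the preconditioner for $\mathcal M$ is

$$Z=\mathcal E(S,\;B^{\mathsf T}W\ell,\;\theta Z_{00}). \tag{10}$$

A heuristic count explains the construction. Damping $\Pi$ by a factor of 4 changes the condition number by at most 4, which two iterations can compensate. After damping by $4^{-k}$, the term $\Pi$ matters only for fields that are nearly constant on clusters with spectral gap $4^{-k}$. By Cheeger's inequality, such clusters can be separated by cutting a fraction of about $2^{-k}$ of the edges. Level $k$ is thus visited $2^k$ times and has size about $n2^{-k}$. There is no slack in this balance, which is why every further loss per level is kept to $1+O(1/J)$.

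### 3.1. Damped Hierarchy

For $k<J$, define on level $k$ the form

$$F_k(x)=\Delta_k(x)+\tau_{k+1}\Pi(c_{k+1}).$$

Its second term does not involve $c_k$. Hence eliminating $c_k$ from $F_k$ gives exactly $E_{k+1}$.

**Lemma 1.** *We have*

$$\theta(\Delta+\Pi)\preceq\operatorname{Sc}(E_0,c_0)\preceq(1+2J)(\Delta+\Pi), \tag{11}$$

$$\|c_i\|^2\le n^{O(1)}\Delta_k(x)\quad\text{for }i\ge k, \tag{12}$$

$$e^{-\varepsilon}F_k\preceq E_k\preceq4e^{\varepsilon}F_k\quad\text{for }k<J. \tag{13}$$

*Proof.* Every part of $\mathcal Q_k$ that is not a singleton has conductance at least $2^{-k}$. For $k=J$, this holds because $G$ is connected and has at most $2^J$ edges. Cheeger's inequality on each part gives

$$\min_{c_k}\|c_k-c_0\|^2\le2\cdot4^k\Delta(c_0).$$

Therefore $\Delta\preceq\operatorname{Sc}(\hat\Delta,c_0)\preceq(1+2J)\Delta$, and (11) follows.

Given $x$, choose the eliminated variables so that $\hat\Delta$ equals $\Delta_k(x)$. By (7), for every $i$,

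$$\|c_0\|\le\lambda^{-1/2}\Delta_k(x)^{1/2},\qquad\|c_i-c_0\|\le2^i\Delta_k(x)^{1/2}.$$

This proves (12). It also gives $\|c_k-c_{k+1}\|\le3\cdot2^k\Delta_k(x)^{1/2}$.

Put $E_k'(x)=\Delta_k(x)+\tau_{k+1}\Pi(c_k)$, so that $E_k'\preceq E_k\preceq4E_k'$. The triangle inequality and (6) yield

$$\big|E_k'(x)^{1/2}-F_k(x)^{1/2}\big|\le(\tau_{k+1}C_0)^{1/2}\|c_k-c_{k+1}\|\le\frac\varepsilon2\,\Delta_k(x)^{1/2}.$$

Both $E_k'$ and $F_k$ dominate $\Delta_k$. Thus $E_k'\approx_\varepsilon F_k$, which proves (13). ∎

### 3.2. Compression of the Projector

An application of (5) costs a solve on the whole network. On piecewise constant fields, a much smaller network suffices.

**Lemma 2.** *For each $k$, a symmetric operator $A_k\approx_\varepsilon E_k$ can be constructed at cost $\tilde O(n)$ and applied at cost $\tilde O(n2^{-k})$.*

*Proof.* For $Q\in\mathcal Q_k$, consider the subnetwork formed by the arcs anchored in $Q$. Let $B_Q$ be its incidence matrix, with the ground treated as an ordinary node, and put $L_Q=B_Q^{\mathsf T}WB_Q$. Let $T_Q$ be the matrix whose rows are the vectors $t_e$ of these arcs. If $c_k$ has the value $c_Q$ on $Q$, then $\ell c_k$ equals $T_Qc_Q$ on the subnetwork.

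We split the $r$ columns of $T_Q$ into gradients and loop parts:

$$\Theta_Q=L_Q^+B_Q^{\mathsf T}WT_Q,\qquad R_Q=T_Q-B_Q\Theta_Q.$$

Since $B_Q^{\mathsf T}WR_Q=0$,

$$\|B_Q\phi+T_Qc_Q\|_W^2=L_Q(\phi+\Theta_Qc_Q)+\|R_Qc_Q\|_W^2.$$

Let $U_Q$ be the set of *terminals* of the subnetwork, that is, its nodes that are the ground or also belong to another subnetwork. Minimizing first over the remaining nodes gives

$$\Pi(c_k)=\min_\phi\sum_Q\Big[\operatorname{Sc}(L_Q,U_Q)\big((\phi+\Theta_Qc_Q)|_{U_Q}\big)+\|R_Qc_Q\|_W^2\Big], \tag{14}$$

where $\phi$ now ranges over potentials on the terminals that vanish at the ground.

A terminal other than the ground meets two arcs whose anchors form a cut edge of $G$. Each cut edge accounts for $O(1)$ terminals, and each node other than the ground meets $O(1)$ arcs. Consequently,

$$\sum_Q|U_Q|=\tilde O(n2^{-k}).$$

Use (T2), on each connected component, to replace $\operatorname{Sc}(L_Q,U_Q)$ by a sparse Laplacian with accuracy $\varepsilon/2$. This turns (14) into a form $\Pi'\approx_{\varepsilon/2}\Pi$ on the fields $c_k$.

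Gluing the sparse graphs at their terminals yields a network with $\tilde O(n2^{-k})$ arcs, grounded incidence matrix $\tilde B$, and weights $\tilde W$. On an arc coming from $Q$, let $\tilde\ell c_k$ be the difference of $\Theta_Qc_Q$ along that arc. The matrix $\tilde B^{\mathsf T}\tilde W\tilde B$ is invertible, being spectrally equivalent to a Schur complement of $B^{\mathsf T}WB$. We have

$$\Pi'=\tilde\ell^{\mathsf T}\big(\tilde W-\tilde W\tilde B(\tilde B^{\mathsf T}\tilde W\tilde B)^{-1}\tilde B^{\mathsf T}\tilde W\big)\tilde\ell+\operatorname{diag}_Q\big(R_Q^{\mathsf T}WR_Q\big). \tag{15}$$

Each row of $\tilde\ell$ has at most $r$ nonzero entries, and the last term has blocks of size $r\times r$.

Let $\tilde\Pi$ be (15) with all $L_Q^+$ and the remaining inverse replaced according to (T1). The local replacements change $B_Q\Theta_Qc_Q$ and $R_Qc_Q$ by at most $\delta_0\|T_Qc_Q\|_W$ in the $W$-norm. The sparse Laplacians are at most twice the Schur complements. Hence $\|\tilde\ell c_k\|_{\tilde W}\lesssim\|\ell c_k\|_W$, and $\tilde\ell c_k$ changes by $O(\delta_0)\|\ell c_k\|_W$ in the $\tilde W$-norm. The last replacement changes the form by at most $\delta_0\|\tilde\ell c_k\|_{\tilde W}^2$. By (6) and (12), for $c$ large,

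$$|\tilde\Pi(c_k)-\Pi'(c_k)|\le O(\delta_0)\|c_k\|^2\le\frac\varepsilon4\Delta_k(x).$$

Since $\tau_k\le1$ and $\varepsilon\le1/2$, the form $A_k(x)=\tilde\Delta_k(x)+\tau_k\tilde\Pi(c_k)$ satisfies $A_k\approx_\varepsilon E_k$.

The subnetworks have total size $O(n)$, which gives the setup cost. An application uses only the compressed matrices and one solve on the compressed network. ∎

### 3.3. Preconditioned System

We first record that block elimination tolerates inexact solves.

**Lemma 3.** *Let $F=\begin{bmatrix}D&C\\C^{\mathsf T}&F_{zz}\end{bmatrix}$ be positive definite in the variables $(y,z)$, and let $E=\operatorname{Sc}(F,z)$. Suppose that $F_{zz}\preceq\mu E$ with $\mu\ge1$, and that $S$ satisfies (1) for $D$ with $\delta\le\varepsilon/(4\sqrt\mu)$. If $\alpha E^{-1}\preceq Z'\preceq\beta E^{-1}$ with $0<\alpha\le1\le\beta$, then*

$$\alpha e^{-\varepsilon}F^{-1}\preceq\mathcal E(S,C,Z')\preceq\beta e^{\varepsilon}F^{-1}.$$

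*Proof.* We have $F(y,z)=\|y+D^{-1}Cz\|_D^2+E(z)$, whereas $\mathcal E(S,C,E^{-1})$ is the inverse of the form $\|y+SCz\|_{S^{-1}}^2+E(z)$. Moreover,

$$\|(S-D^{-1})Cz\|_D\le\delta\|Cz\|_{D^{-1}}\le\delta F_{zz}(z)^{1/2}\le\delta\sqrt\mu\,E(z)^{1/2}.$$

Replacing $D^{-1}Cz$ by $SCz$ therefore changes $F$ by a factor of at most $e^{2\delta\sqrt\mu}$. Replacing the norm $\|\cdot\|_D$ by $\|\cdot\|_{S^{-1}}$ costs at most $e^{2\delta}$. This proves the claim for $Z'=E^{-1}$. The general case follows because both summands of $\mathcal E$ are positive semidefinite. ∎

**Proposition 1.** *The preconditioner (10) satisfies $(\log n)^{-4}\mathcal M^{-1}\lesssim Z\lesssim\mathcal M^{-1}$.*

*Proof.* We show by descending induction that

$$\kappa_k^{-1}E_k^{-1}\preceq Z_k\preceq E_k^{-1}. \tag{16}$$

For $k=J$, this follows from Lemma 2.

For $k<J$, write $x=(c_k,z)$ and $\tilde F=\tilde\Delta_k+\tau_{k+1}\Pi(c_{k+1})$. Then $\tilde F\approx_{\varepsilon/2}F_k$ and $\operatorname{Sc}(\tilde F,z)\approx_{\varepsilon/2}E_{k+1}$. The first block row of $\tilde F$ is $[D_k\;\;C_k]$. By (6), (7), and (12),

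$$\tilde F(0,z)\lesssim\sum_{i>k}\|c_i\|^2\le n^{O(1)}E_{k+1}(z).$$

Thus Lemma 3 applies with $\mu=n^{O(1)}$, and the induction hypothesis gives

$$e^{-2\varepsilon}\kappa_{k+1}^{-1}F_k^{-1}\preceq Y_k\preceq e^{2\varepsilon}F_k^{-1}.$$

By (13) and Lemma 2, $e^{-2\varepsilon}F_k\preceq A_k\preceq4e^{2\varepsilon}F_k$. The eigenvalues of $Y_kA_k$ therefore lie in $[a,b]$, where

$$a=e^{-4\varepsilon}/\kappa_{k+1},\qquad b=4e^{4\varepsilon},\qquad a+b=s_k.$$

By (9), the eigenvalues of $e^{\varepsilon}Z_kA_k$ are their images under $t\mapsto4t(s_k-t)/s_k^2$. These lie in $[4ab/(a+b)^2,\,1]$, and

$$\frac{(a+b)^2}{4ab}=\frac b{4a}+\frac12+\frac a{4b}\le e^{8\varepsilon}\kappa_{k+1}+1.$$

Passing from $A_k$ to $E_k$ proves (16) with $\kappa_k=e^{10\varepsilon}(\kappa_{k+1}+1)$.

Since $\varepsilon=1/J$, we obtain $\kappa_0\le(J+1)e^{10\varepsilon(J+1)}\lesssim J$. Taking the $c_0$-block in (16) and using (11) and $\theta\asymp J^{-2}$ gives

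$$J^{-4}(\Delta+\Pi)^{-1}\lesssim\theta Z_{00}\preceq(\Delta+\Pi)^{-1}.$$

Finally, apply Lemma 3 to $F=\mathcal M$ with $y=\phi$ and $z=v$. Its hypothesis holds with $\mu=n^{O(1)}$, because $\mathcal M(0,v)\lesssim\|v\|^2\le\lambda^{-1}\Delta(v)$. ∎

### 3.4. Analysis of the Computational Complexity

**Proposition 2.** *Every coupled system has a fast solver.*

*Proof.* The partitions, the matrices $\tilde\Delta_k$, and the operators $S_k$ and $A_k$ cost $\tilde O(n)$ on each of the $J+1$ levels. The matrix $A_J$ has size $r\times r$ and is inverted directly. There are $\tilde O(n)$ randomized calls, so all of them succeed with high probability.

An application of $Z_k$ uses $Y_k$ twice and $A_k$ once. An application of $Y_k$ uses $Z_{k+1}$ once, plus $\tilde O(n2^{-k})$ operations. The cost $N_k$ of applying $Z_k$ thus obeys

$$N_k\le2N_{k+1}+\tilde O(n2^{-k}),$$

with the same logarithmic factor on every level. Hence $N_0=\tilde O(n)$, and (10) adds $\tilde O(n)$ operations. By Proposition 1, a constant multiple of $Z$ satisfies (2). ∎

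## 4. Applications

In both applications, the vertices of $G$ are the $n$ simplices of the mesh. Two of them are adjacent if they share a mesh vertex. This graph is connected and has bounded degree.

### 4.1. Truss Stiffness Matrices

**Proposition 3.** *The stiffness matrix (3) of every well-shaped, stiffly connected truss has a fast solver.*

*Proof.* For each simplex $T$ with barycenter $x_T$, introduce an infinitesimal rigid motion

$$\varrho_T(x)=b_T+\omega_T(x-x_T),$$

where $\omega_T$ is skew-symmetric. Put $R_T=\sum_{p\in T}|u_p-\varrho_T(x_p)|^2$.

The energy of the bars of $T$ and the form $\min_{\varrho_T}R_T$ have the same kernel, namely the rigid motions. The admissible simplices form a compact set up to translation. The two forms are therefore uniformly equivalent, and

$$A(u)\asymp\min_{(\varrho_T)}\sum_TR_T. \tag{17}$$

A rigid motion is determined by its values at the vertices of a facet. By compactness again, if $T$ and $T'$ share a facet, then

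$$|\omega_T-\omega_{T'}|^2+|\varrho_T(x_T)-\varrho_{T'}(x_T)|^2\lesssim R_T+R_{T'}. \tag{18}$$

Set $\eta=\lambda=n^{-5}$ and consider

$$\mathcal M=\sum_{TT'\in G}|\omega_T-\omega_{T'}|^2+\lambda\sum_T|\omega_T|^2+\sum_TR_T+\eta\|u\|^2.$$

This is a coupled system with $v=(\omega_T)$ and $r=d(d-1)/2$. Its nodes are the ground and the scalar components of all $u_p$ and $b_T$. Each component of $u_p-b_T-\omega_T(x_p-x_T)$ is an arc of weight 1 anchored at $T$. Each component of $u_p$ is joined to the ground by an arc with weight $\eta$ and $t_e=0$, anchored at a simplex containing $p$. Arcs that share a node other than the ground have anchors with a common mesh vertex, as required.

We claim that

$$\operatorname{Sc}(\mathcal M,u)\asymp A+\eta I. \tag{19}$$

The lower bound is immediate from (17). For the upper bound, choose the minimizers in (17). They satisfy $|\omega_T|^2\lesssim\sum_{p\in T}|u_p|^2$. By stiff connectivity, two simplices with a common vertex are joined by a chain of $O(1)$ simplices that contain this vertex and successively share facets. Summing (18) along these chains bounds the first term of $\mathcal M$ by a constant times $A(u)$. This proves (19).

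It remains to remove $\eta$. Keep the minimizers and fix a simplex $T_0$. Any other simplex is reached from $T_0$ through at most $n$ facets, and the mesh has diameter $O(n)$. By (17) and (18),

$$|u_p-\varrho_{T_0}(x_p)|\lesssim n^2A(u)^{1/2}\quad\text{for all }p.$$

Hence $\ker A$ consists of the rigid motions, and the nonzero eigenvalues of $A$ are $\gtrsim n^{-5}$.

Let $P_0$ be the orthogonal projector onto $(\ker A)^\perp$. It can be applied at cost $O(n)$, since the kernel is explicit and of bounded dimension. By (19),

$$A^+\asymp P_0(A+\eta I)^{-1}P_0\asymp P_0(\mathcal M^{-1})_{uu}P_0.$$

Proposition 2 and (2) complete the proof. ∎

*Remark.* The proof uses (3) only through (17). It therefore also covers linear finite elements for elasticity with traction boundary conditions and uniformly bounded, uniformly elliptic moduli. No Korn constant of the domain enters.

### 4.2. 1-Laplacians

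Let $X$ be a well-shaped mesh of a convex polyhedron $\Omega\subset\mathbb R^3$ with $n$ tetrahedra. The aspect ratio of $\Omega$ is unrestricted. Write $\partial=\partial_2^X$ and $B=\partial_3^X$. Then $B$ is the incidence matrix of the dual network, whose nodes are the tetrahedra, whose arcs are the triangles, and whose ground is the exterior.

Anchor each triangle $f$ at a tetrahedron $a(f)$ containing it. Let $\psi_f$ be the lowest-order Raviart–Thomas function with unit flux through $f$, and set $t_f=\int_\Omega\psi_f$. Take $r=3$ and $\lambda=n^{-2}$. With $\nu_f$ the unit normal of $f$, put

$$\Delta'(v)=\Delta(v)+\sum_{f\subset\partial\Omega}|\nu_f\times v_{a(f)}|^2.$$

The next lemma is a decomposition in the spirit of [6]. It is proved in the Appendix.

**Lemma 4.** *For every 2-chain $x$ of $X$,*

$$\|\partial x\|^2\asymp\min_{\phi,v}\big(\|x-B\phi-\ell v\|^2+\Delta'(v)\big). \tag{20}$$

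*Moreover, every $j$ with $B^{\mathsf T}j=0$ equals $\partial^{\mathsf T}a$ for some $a$ with $\|a\|\lesssim n\|j\|$.*

**Proposition 4.** *For every subcomplex $K\subset X$, the 1-Laplacian of $K$ has a fast solver.*

*Proof.* Let $\partial_1,\partial_2$ be the boundary matrices of $K$. The matrix $U=\partial_2^{\mathsf T}\partial_2$ is the principal submatrix of $\partial^{\mathsf T}\partial$ on the triangles of $K$. Set $\eta=n^{-4}$.

*Step 1: a fast solver for $U+\eta I$.* Let $D$ be diagonal, with entry $1/(1+\eta)$ on the triangles of $K$ and zero elsewhere. Put $W=I-D$ and $\mathcal T(\phi,v)=B\phi+\ell v$. For $b$ and $x$ supported in $K$, (20) gives

$$b^{\mathsf T}(U+\eta I)^{-1}b\asymp\max_{x,\phi,v}\big(2b^{\mathsf T}x-\eta\|x\|^2-\|x-\mathcal T(\phi,v)\|^2-\Delta'(v)\big).$$

The maximum over $x$ is attained at $x=D(b+\mathcal T(\phi,v))$. Substituting this and maximizing over $(\phi,v)$, we find on the triangles of $K$ that

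$$(U+\eta I)^{-1}\asymp D+D\mathcal T\mathcal M^{-1}\mathcal T^{\mathsf T}D,\qquad\mathcal M=\Delta'(v)+\|B\phi+\ell v\|_W^2.$$

Here $\mathcal M$ is a coupled system. The weights lie in $(0,1]$. Each boundary term of $\Delta'$ is represented by three loops at the ground. The anchors of two triangles of one tetrahedron share a mesh vertex. Proposition 2 and (2) now give the solver.

*Step 2: the nonzero eigenvalues of $U$ are $\gtrsim\eta$.* Let $j=\partial_2^{\mathsf T}a_0$, and extend $a_0$ by zero to $X$. Then $\partial^{\mathsf T}a_0$ is a circulation on the dual network that equals $j$ on $K$.

Subtract circulations supported on the arcs outside $K$ until the flow on these arcs is confined to a spanning forest of them. By conservation, the flow on each forest arc is then at most $\|j\|_1$ in absolute value. The resulting circulation $\tilde j$ extends $j$ and satisfies $\|\tilde j\|\lesssim n\|j\|$.

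By Lemma 4, $\tilde j=\partial^{\mathsf T}a$ with $\|a\|\lesssim n^2\|j\|$. The restriction of $a$ to $K$ is a preimage of $j$ under $\partial_2^{\mathsf T}$, which proves the bound.

The graph Laplacian $L_0=\partial_1\partial_1^{\mathsf T}$ has nonzero eigenvalues $\gtrsim n^{-2}\ge\eta$, and $L_0+\eta I$ has a fast solver by (T1).

*Step 3: assembly.* The ranges of $\partial_2$ and $\partial_1^{\mathsf T}$ are orthogonal. Since $\mu/(\mu+\eta)^2\asymp1/\mu$ for $\mu\gtrsim\eta$, the singular value decompositions of $\partial_1$ and $\partial_2$ give

$$L_1^+\asymp\partial_2(U+\eta I)^{-2}\partial_2^{\mathsf T}+\partial_1^{\mathsf T}(L_0+\eta I)^{-2}\partial_1. \tag{21}$$

Spectral equivalence does not survive squaring in general, so we use accurate solves. Let $M$ be $U+\eta I$ or $L_0+\eta I$. Its condition number is $O(n^4)$. If $S$ satisfies (1) with $\delta$ a small multiple of $n^{-2}$, then

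$$\|(S-M^{-1})b\|\le\delta\operatorname{cond}(M)^{1/2}\|M^{-1}b\|\le\tfrac12\|M^{-1}b\|.$$

Hence $S^2\asymp M^{-2}$. Inserting these operators into (21) yields a matrix that is spectrally equivalent to $L_1^+$ and can be applied at cost $\tilde O(n)$. The claim follows from (2). ∎

## 5. Conclusion

Well-shaped, stiffly connected trusses, and 1-Laplacians of arbitrary subcomplexes of well-shaped convex meshes, can be solved in nearly linear time. Cycles enter only through a projector applied by graph Laplacian solves, so their number does not affect the cost.

The results are asymptotic and assume exact arithmetic. The logarithmic factors have not been optimized, and we report no experiments. Strongly graded meshes and large stiffness contrasts are not covered. For 1-Laplacians, $n$ is the size of the ambient mesh, and the results in [11–14] include some complexes that lie outside our hypotheses.

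## Appendix A. Proof of Lemma 4

Identify $v$ with a piecewise constant vector field. For coefficient vectors $j$ on triangles and $a$ on edges, let $j_h=\sum_fj_f\psi_f$, and let $a_h$ be the lowest-order Nédélec field with edge integrals $a$. Then

$$\|j_h\|_{L^2}\asymp\|j\|,\qquad\|a_h\|_{L^2}\asymp\|a\|,\qquad\operatorname{curl}a_h=(\partial^{\mathsf T}a)_h.$$

Since $\psi_f$ is supported on at most two adjacent tetrahedra,

$$\Big|j^{\mathsf T}\ell v-\int_\Omega j_h\cdot v\Big|\lesssim\|j\|\,\Delta(v)^{1/2}. \tag{22}$$

**Upper bound for $\|\partial x\|$.** Integrate $\int_\Omega\operatorname{curl}a_h\cdot v$ by parts on each tetrahedron. The tangential trace of $a_h$ is continuous, so only the jumps of $v$ and its tangential boundary values remain. The integral is therefore $\lesssim\|a\|\Delta'(v)^{1/2}$ in absolute value.

Together with (22) for $j=\partial^{\mathsf T}a$, this gives $\|\partial\ell v\|\lesssim\Delta'(v)^{1/2}$. Since $\partial B=0$ and $\|\partial\|\lesssim1$, the left side of (20) is bounded by a constant times the right side.

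**Vector potentials.** Let $B^{\mathsf T}j=0$, so that $\operatorname{div}j_h=0$. On a convex polyhedron, there are divergence-free fields $z,y\in H^1(\Omega)^3$ with

$$\operatorname{curl}z=j_h,\quad z\cdot\nu=0\text{ on }\partial\Omega,\qquad\operatorname{curl}y=z,\quad y\times\nu=0\text{ on }\partial\Omega,$$

and they satisfy $\|\nabla z\|_{L^2}\le\|j_h\|_{L^2}$ and $\|\nabla y\|_{L^2}\le\|z\|_{L^2}$ [22].

The edge interpolant is well defined and stable for $H^1$ fields whose curl is a Raviart–Thomas field, and it preserves that curl [23]. Interpolating $z$ thus gives a vector $a$ with

$$\partial^{\mathsf T}a=j,\qquad\|a\|\lesssim\|z\|_{L^2}+\|j\|. \tag{23}$$

The field $z$ has mean zero, and $\operatorname{diam}\Omega\lesssim n$. Poincaré's inequality on a convex set, whose constant is at most the diameter, yields $\|z\|_{L^2}\lesssim n\|j\|$. This proves the last assertion of the lemma.

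For a constant vector $c$ and a point $x_0\in\Omega$, integration by parts gives

$$2\int_\Omega y\cdot c=\int_\Omega z\cdot\big(c\times(x-x_0)\big).$$

This bounds the mean of $y$. With Poincaré's inequality, we obtain $\|y\|_{L^2}\lesssim n\|z\|_{L^2}$.

**Lower bound for $\|\partial x\|$.** By duality, the square root of the minimum in (20) is the maximum of $j^{\mathsf T}x$ over all $j$ with

$$B^{\mathsf T}j=0,\qquad\|j\|^2+\sup_{v\ne0}\frac{(j^{\mathsf T}\ell v)^2}{\Delta'(v)}\le1.$$

Take such a $j$ with its potentials $z,y$, and let $v$ consist of the means of $y$ on the tetrahedra. The tetrahedra around any vertex of $X$ are connected through triangles. Local Poincaré and trace inequalities, together with $y\times\nu=0$ and $\lambda=n^{-2}$, give

$$\|y-v\|_{L^2}^2+\Delta'(v)\lesssim\|\nabla y\|_{L^2}^2+\lambda\|y\|_{L^2}^2\lesssim\|z\|_{L^2}^2.$$

Integrating by parts and using (22), we obtain

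$$\|z\|_{L^2}^2=\int_\Omega y\cdot j_h\le|j^{\mathsf T}\ell v|+O(\|j\|\,\|z\|_{L^2})\lesssim\|z\|_{L^2}.$$

Thus $\|z\|_{L^2}\lesssim1$, and (23) gives $j=\partial^{\mathsf T}a$ with $\|a\|\lesssim1$. Therefore $j^{\mathsf T}x=a^{\mathsf T}\partial x\lesssim\|\partial x\|$, which completes the proof. ∎
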